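# The Markovian characterization of conformal loop ensembles for all κ ∈ (8/3, 8)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sheffield and Werner proved that conformal invariance and restriction characterize CLE$_\kappa$, $\kappa\in(8/3,4]$, among ensembles of disjoint simple loops. They asked what happens when loops may touch. We give the complete classification: the only non-trivial solutions are the outer boundaries of the outermost loops of CLE$_\kappa$, $\kappa\in(8/3,8)$. The proof rests on a new characterization of SLE. A conformally invariant law on simple curves for which the sampling of two curves commutes has a central charge $c$, satisfies $c\le1$, and is an SLE$_\kappa(\rho)$. No Markov property along the curve is assumed.

## 1. Results

### 1.1 The classification

A *configuration* in the unit disc $\mathbb D$ is a countable family $\Gamma$ of pairwise disjoint Jordan domains $O\subset\mathbb D$, only finitely many of which have diameter greater than $\varepsilon$, for each $\varepsilon>0$. We call these domains *loops*, and say that $O$ *meets* a set if $\overline O$ does. Loops may touch each other and $\partial\mathbb D$. The σ-field is generated by the events that two given points lie in the same loop.

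An *ensemble* is a law $P$ on configurations with the following two properties.

**(I) Invariance.** $P$ is invariant under the conformal automorphisms of $\mathbb D$. Conformal mapping then defines a law $P_V$ in every simply connected domain $V\ne\mathbb C$.

**(R) Restriction.** Let $A\subset\overline{\mathbb D}$ be a compact connected set that meets $\partial\mathbb D$. Let $\Gamma_A$ be the set of loops meeting $A$, and put $X_A=A\cup\bigcup_{O\in\Gamma_A}\overline O$. Given $\Gamma_A$, the families $\Gamma|_V=\{O:O\subset V\}$ in the components $V$ of $\mathbb D\setminus X_A$ are independent, with laws $P_V$.

The choice $A=\overline{\mathbb D}\setminus U$ gives the restriction axiom of [SW]. For loops that can touch the boundary, one must also allow sets $A$ that do not cover $\partial\mathbb D$. Otherwise the axiom would say nothing about ensembles whose boundary-touching loops fill the disc.

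There are two trivial ensembles, $\Gamma=\emptyset$ and $\Gamma=\{\mathbb D\}$. The *filled* CLE$_\kappa$ consists of the maximal domains enclosed by outer boundaries of CLE$_\kappa$ loops.

**Theorem 1.** *The non-trivial ensembles are exactly the filled CLE$_\kappa$, $\kappa\in(8/3,8)$.*

This answers the open problem in the last section of [SW]. Passing to outer boundaries is unavoidable, since a set $A$ as in (R) meets a closed curve exactly when it meets its filling.

### 1.2 SLE from commutation

A *chord* $\eta$ of a Jordan domain is a simple arc from a boundary point $a$ to a different boundary point $b$, otherwise inside the domain. Its *base* is the counterclockwise boundary arc from $a$ to $b$. It cuts the domain into the *hull* $K(\eta)$, which is adjacent to the base, and the *pocket* $V(\eta)$. In the upper half-plane $\mathbb H$ with $a<b$, the hull is the bounded part.

Let $Q$ be a dilation-invariant law on chords of $\mathbb H$ from $0$ to $\infty$, with conformal images $Q_{V,a,b}$. For $V\subset\mathbb H$ and a conformal map $\phi:V\to\mathbb H$, put $H_V(a,b)=\phi'(a)\phi'(b)/(\phi(a)-\phi(b))^2$. Fix $h>0$ and define
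$$m_V=\iint H_V(a,b)^h\,Q_{V,a,b}\,da\,db,\qquad m=m_{\mathbb H},$$
where $a,b$ range over the real points near which $V$ agrees with $\mathbb H$.

**Theorem 2.** *Suppose that, on pairs of chords whose hulls have disjoint closures,*
$$m(d\eta)\,m_{V(\eta)}(d\eta')=m(d\eta')\,m_{V(\eta')}(d\eta).\tag{1}$$
*Then $Q$ is SLE$_\kappa(\rho)$ with force point $0^+$, for some $\kappa\in(0,4]$ and $\rho>-2$ with $h=(\rho+2)(\rho+6-\kappa)/(4\kappa)$.*

### 1.3 Previous results

Sheffield and Werner [SW] proved Theorem 1 for loops with disjoint closures in $\mathbb D$. They noted that their route to SLE does not appear to extend to touching loops. Sheffield [S1, §5.2] has a uniqueness result for boundary-touching CLE, but it assumes a Markov property for partially traced loops. That the filled CLE$_\kappa$ are ensembles follows from known results (§6.1). The new part of Theorem 1 is that there are no other touching ensembles.

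A second line of work proves uniqueness of measures that are *assumed* to obey the Brownian-loop restriction formula with a given central charge $c\le1$. For chordal measures this is due to Lawler, Schramm and Werner [LSW] for $c=0$, Cai and Gao [CG] for $0<c\le1$, Cai [Ca] for $-2\le c<0$, and Xie [X] for all $c\le1$. For loop measures it is due to Baverez and Jego [BJ]. Theorem 2 derives both the formula and the bound $c\le1$. The classifications of commuting SLEs in [D2, CHW] assume the Markov property along the curves.

We use Xie's method [X] of cancelling an independent random conformal map; see Lemma 3.

**Outline.** Section 3 proves Theorem 2. Section 4 applies it to the excursions of loops away from the boundary. These excursions do not immediately determine the whole loop. In Section 5 we describe in two ways the region between two touching loops and the boundary. This gives an equation that determines the whole loop and also forces the correct range of $\kappa$. Section 6 recovers the ensemble.

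## 2. Tools

### 2.1 Results used without proof

**(A) Simple CLE** [SW]. The non-trivial ensembles whose loops have disjoint closures contained in $\mathbb D$ are the CLE$_\kappa$, $\kappa\in(8/3,4]$.

**(B) Restriction for SLE** [LSW, LW, D1, WW]. Let $\Lambda(A,B)$ be the Brownian loop mass of the loops in $\mathbb H$ that hit both $A$ and $B$. Put $c(\kappa)=(3\kappa-8)(6-\kappa)/(2\kappa)$, which maps $(0,4]$ bijectively onto $(-\infty,1]$. Let $Q$ be SLE$_\kappa(\rho)$, with $\kappa,\rho,h$ as in Theorem 2. If $V$ agrees with $\mathbb H$ near the closed base, then
$$H_V(a,b)^hQ_{V,a,b}(d\eta)=\mathbf 1\{\eta\cap\overline{\mathbb H\setminus V}=\emptyset\}\,e^{c(\kappa)\Lambda(\eta,\mathbb H\setminus V)/2}\,H_{\mathbb H}(a,b)^hQ_{\mathbb H,a,b}(d\eta).$$
For a hull $K$ and a real point $x\notin\overline K$, let $\sigma(K,x)=-S\phi(x)/6\ge0$. Here $S$ is the Schwarzian derivative and $\phi:\mathbb H\setminus\overline K\to\mathbb H$ is conformal. For a simple curve $X$ avoiding $\overline K$, with Loewner maps $g_t$ and driving function $W_t$,
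$$\Lambda(K,X[0,t])=2\int_0^t\sigma(g_s(K),W_s)\,ds.\tag{2}$$

**(C) Welding** [DMS, Theorems 1.2 and 1.4], [S2, Proposition 1.7]. Let $\kappa<4$ and $q_1,q_2>\kappa/2$. An independent SLE$_\kappa(q_1-2;q_2-2)$ cuts a $\sqrt\kappa$-quantum wedge of weight $q_1+q_2$ into independent wedges of weights $q_1$ and $q_2$. Their boundary lengths agree along the curve. A wedge of weight 2 keeps its law when its root is moved by a fixed boundary length.

**(D) Regularity** [Be, RS]. For $\kappa\le4$, arcs of SLE$_\kappa$ have dimension $1+\kappa/8$. For $\kappa<4$, the maps $g_t^{-1}$ are Hölder continuous on bounded sets, with an exponent $\alpha(\kappa)>0$.

SLE$_\kappa(\kappa-2)$ does not touch the boundary between its endpoints. Away from these endpoints it is locally absolutely continuous with respect to SLE$_\kappa$, so local statements such as (D) apply to it.

### 2.2 Cancellation

Let $\mathcal S$ be the set of holomorphic self-maps $\psi$ of $\mathbb C\setminus(-\infty,0]$ that commute with conjugation and satisfy $\psi(1)=1$, $\psi'(1)\ge0$. Under composition and locally uniform convergence it is a compact semigroup. Write $\mu*\nu$ for the image of $\mu\otimes\nu$ under $(\psi_1,\psi_2)\mapsto\psi_1\circ\psi_2$.

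Suppose that $U\subset\mathbb H$ is simply connected and agrees with $\mathbb H$ near each point of $(0,\infty)$. Let $\psi_U:\mathbb H\to U$ be the conformal map that preserves $(0,\infty)$ and fixes 1. By reflection, $\psi_U\in\mathcal S$.

The next lemma is a two-sided version of [X, §2] that also allows constant maps.

**Lemma 3.** *Let $\mu,\nu,\nu'$ be finite measures on $\mathcal S$ with $\mu(\psi'(1)>0)>0$. If $\mu*\nu=\mu*\nu'$, or if $\nu*\mu=\nu'*\mu$, then $\nu=\nu'$.*

*Proof.* Conjugation by $(\sqrt z-1)/(\sqrt z+1)$ turns $\psi$ into a self-map $\sum_{k\ge1}a_kz^k$ of $\mathbb D$, with real coefficients and $a_1=\psi'(1)$. Let $T_\psi f=f\circ\psi$, acting on polynomials modulo $z^{n+1}$. Each tensor power $T_\psi^{\otimes p}$ is triangular, with powers of $a_1$ on the diagonal. So $\int T_\psi^{\otimes p}d\mu$ is invertible.

Since $T_{\psi_1\circ\psi_2}=T_{\psi_2}T_{\psi_1}$, either hypothesis gives $\int T_\psi^{\otimes p}d\nu=\int T_\psi^{\otimes p}d\nu'$. These matrices contain all joint moments of the bounded variables $a_k$. ∎

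### 2.3 Harmonic measure exponents

Suppose that $p$ tends to a point $w$ along a boundary arc of a Jordan domain $U$. Let $\ell_U(p)$ be minus the logarithm of the harmonic measure in $U$ of the subarc from $p$ to $w$. Changing the base point, or changing $U$ away from $w$, changes $\ell_U$ by $O(1)$.

**Lemma 4.** *Let $\kappa<4$. Let $\eta$ be an SLE$_\kappa(\kappa-2)$ chord of $D$ starting at $a$, with hull $K$ and pocket $V$. Almost surely:*

*(a) $\ell_V/\ell_K\to\kappa/(4-\kappa)$ as $p\to a$ along $\eta$.*

*(b) $\ell_V/\ell_D\to(4+\kappa)/(4-\kappa)$ as $p\to a$ along $\partial V\cap\partial D$.*

*(c) For almost every $w\in\eta$ with respect to harmonic measure in $V$, $\ell_K/\ell_V\to(4+\kappa)/(4-\kappa)$ as $p\to w$ along $\eta$.*

*Proof.* Put $e(q)=q/2-\kappa/4$. In a wedge of weight $q>\kappa/2$, parametrized by $\mathbb H$ with root 0, the boundary length of $[0,x]$ is $x^{e(q)+o(1)}$ as $x\to0$. Indeed, by the radial–lateral decomposition of the field, the length of $[e^{-n-1},e^{-n}]$ is $\exp(-e(q)n+o(n))$ times a stationary factor with some positive and negative moments, and Borel–Cantelli applies. At a fixed boundary point other than the root there is no logarithmic singularity, and the same argument gives the exponent $1+\kappa/4$.

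Now cut a wedge of weight $\kappa+2$ by $\eta$. By (C), $V$ has weight 2 and $K$ has weight $\kappa$. Equating lengths gives the limit $e(\kappa)/e(2)$ in (a) and the limit $e(\kappa+2)/e(2)$ in (b).

Statement (c) is local, so it suffices to prove it for SLE$_\kappa$. This curve cuts a wedge of weight 4 into independent wedges $V,K$ of weight 2. At a Lebesgue-typical boundary point of $V$, in its own half-plane parametrization, the exponent in $V$ is $1+\kappa/4$. The boundary length from the root to this point is independent of the wedge $K$. By re-rooting, the exponent in $K$ is $e(2)=1-\kappa/4$. ∎

## 3. Proof of Theorem 2

### Step 1. There is a central charge

We show that there is a real number $c$ with the following property. For every simple curve $X$ from $0$ to $\infty$ in $\mathbb H$, with left side $L$,
$$m_L(d\eta)=\mathbf 1\{\eta\cap X=\emptyset\}\,e^{c\Lambda(\eta,X)/2}\,m(d\eta)\qquad\text{on }\{a<b<0\}.\tag{3}$$

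**Test functions.** Identify a chord having $a<b$ with the triple $(\overline K,a,b)$, and use the Hausdorff distance on $\overline K$. A *test function* is a bounded Lipschitz function $G$ that vanishes unless $\overline K\subset E$ and $b-a\ge\delta$. Here $\delta>0$, and $E$ is a compact set that we call the *carrier*. Such sets of chords have finite $m$-mass.

Let $f:\mathbb H\to V$ be conformal, where $V$ agrees with $\mathbb H$ near $E$ and $f^{-1}(E)$ is bounded. Put
$$G^f(\eta)=(f'(a)f'(b))^{1-h}G(f(\eta)).$$
This is a test function, $m_V(G)=m(G^f)$, and $(G^f)^g=G^{f\circ g}$. If $f$ and $g$ are close to the identity on a fixed complex neighbourhood of $E$, Cauchy's estimates give
$$|m(G^f)-m(G^g)|\le C\sup|f-g|,\tag{4}$$
with the supremum taken over that neighbourhood.

The maps $\theta_s(z)=z/\sqrt{1-4sz^2}=z+2sz^3+O(s^2)$, $s\ge0$, form a semigroup of conformal maps of $\mathbb H$ into itself. Take a test function $F_0\ge0$ with $m(F_0)>0$. By (4), $s\mapsto m(F_0^{\theta_s})$ is Lipschitz for small $s$. Choose a small $s_0$ at which it is differentiable, and put $F=F_0^{\theta_{s_0}}$. Then $m(F)>0$, and for some real $\beta$,
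$$m(F^{\theta_s})=m(F)+\beta s+o(s).$$
Define $c=\beta/m(F\cdot\operatorname{hcap}K)$.

**Differentiating along $X$.** Let $\mathbb H_t=\mathbb H\setminus X[0,t]$ and $f_t=g_t^{-1}$. Take a test function $G$ whose carrier avoids $X[0,T]$. Put $G_t=G^{f_t}$ and
$$u(t)=m_{\mathbb H_t}(G)=m(G_t).$$
By (4), $u$ is Lipschitz on $[0,T]$. Fix a point $t<T$ of differentiability, and write $x=W_t$. Integrate $F((\eta-x)/\varepsilon)\,G_t(\eta')$ against both sides of (1) and divide by $\varepsilon^{2-2h}$. For small $\varepsilon$ this gives
$$\int m(d\eta)F(\eta)\,m_{V(x+\varepsilon\eta)}(G_t)=\int m(d\eta')G_t(\eta')\,m_{(V(\eta')-x)/\varepsilon}(F).\tag{5}$$

On the left, $V(x+\varepsilon\eta)$ is the image of $\mathbb H$ under a map equal to $z-\varepsilon^2\operatorname{hcap}K(\eta)/(z-x)+O(\varepsilon^3)$ near the carrier of $G_t$. There we also have $f_t^{-1}\circ f_{t+s}(z)=z-2s/(z-x)+o(s)$. By (4), the left side of (5) is
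$$m(F)u(t)+\tfrac12\varepsilon^2u'(t)\,m(F\cdot\operatorname{hcap}K)+o(\varepsilon^2).$$

On the right, take the conformal map $f:\mathbb H\to V(\eta')$ with $f(0)=x$, $f'(0)=1$, $f''(0)=0$. Then $f(z)=x+z+\sigma z^3+O(z^4)$ with $\sigma=\sigma(K(\eta'),x)$. By Koebe's theorems, $\sigma$ is bounded and the error is uniform on the support of $G_t$. Hence
$$(f(\varepsilon z)-x)/\varepsilon=\theta_{\varepsilon^2\sigma/2}(z)+O(\varepsilon^3),$$
and the right side of (5) is
$$m(F)u(t)+\tfrac12\varepsilon^2\beta\,m(G_t\sigma)+o(\varepsilon^2).$$

Comparing the two sides gives $u'(t)=c\,m_{\mathbb H_t}(G\sigma_t)$, where $\sigma_t(\eta)=\sigma(g_t(K(\eta)),W_t)$. Test functions determine measures, so
$$m_{\mathbb H_t}=m+c\int_0^t\sigma_s\,m_{\mathbb H_s}\,ds$$
on hulls that avoid $X[0,T]$. For a fixed carrier and a fixed $\delta$, the functions $\sigma_s$ and the total masses are uniformly bounded. This linear equation therefore has the unique solution $m_{\mathbb H_t}=\exp(c\int_0^t\sigma_s\,ds)\,m$.

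Now use (2) and let $t\to\infty$. Viewed from $L$ and reflected across the negative axis, the domains $\mathbb H_t$ converge to $L$ in the Carathéodory sense. This proves (3).

### Step 2. The central charge is at most 1

Let $B=\{a\in[-4,-3],\ b\in[-2,-1]\}$. For $\kappa\le4$, let $S_V$ be the law of SLE$_\kappa$ from $0$ to $\infty$ in $V$, and put
$$r(\eta)=\big(H_{V(\eta)}(0,\infty)/H_{\mathbb H}(0,\infty)\big)^{(6-\kappa)/2\kappa}\in(0,1].$$
Combining (3) with (B) for $\rho=0$ gives an identity of measures in $X$:
$$\int_Bm(d\eta)\,r(\eta)\,e^{(c-c(\kappa))\Lambda(\eta,X)/2}\,S_{V(\eta)}(dX)=S_{\mathbb H}(dX)\iint_BH_L(a,b)^h\,da\,db.\tag{6}$$
The right side has finite mass, since $H_L\le H_{\mathbb H}$. Take $\kappa=4$. To rule out $c>1$, it suffices to show that $\Lambda(\eta,X)$ has infinite mean under $S_{V(\eta)}$, for every $\eta$.

Let $v(z)$ be the probability that $z$ lies to the right of $X$. For SLE$_4$ this is the harmonic measure of $(0,\infty)$ in $V(\eta)$. Extend $v$ by zero to $\overline{K(\eta)}$. It is then subharmonic in $\mathbb H$. Its Riesz measure $\tau$ gives positive mass to any fixed compact subarc $J$ of $\eta\cap\mathbb H$.

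Let $p\in J$ and let $\delta$ be small. The Brownian loops that wind around the annulus $\{\delta<|z-p|<2\delta\}$ have a fixed positive mass, and all of them hit $\eta$. Such a loop $l$ also hits $X$ with probability at least
$$\max_lv\ \ge\ \max_{B(p,\delta)}v\ \ge\ c_0\,\tau(B(p,\delta/2)),$$
by the maximum principle and Jensen's formula.

Sum over $p$ in a maximal $\delta/2$-separated subset of $J$, and then over all small dyadic $\delta$. Each loop is counted a bounded number of times, and each scale contributes at least a constant times $\tau(J)$. So the mean is infinite, and $c\le1$.

### Step 3. Identification

This step follows [X]. Choose $\kappa\le4$ with $c(\kappa)=c$. Let $\nu$ be the image of $\mathbf 1_B\,r\,m$ under $\eta\mapsto\psi_{V(\eta)}$. Let $\mu$ be the law of $\psi_U$, where $U$ is the right side of SLE$_\kappa$ in $\mathbb H$.

Identity (6) says that $\nu*\mu$ depends only on $(\kappa,h)$. By Lemma 3, so does $\nu$, and hence so does $Q$. By (B), the SLE$_\kappa(\rho)$ law with exponent $h$ satisfies the same identity (6). It therefore equals $Q$. ∎

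## 4. Loops that touch the boundary

Fix a non-trivial ensemble. The *contact set* of a loop is $Z(O)=\overline O\cap\partial\mathbb D$. We call $O$ a *boundary loop* if $Z(O)\ne\emptyset$. We pass freely between $\mathbb D$ and $\mathbb H$.

A *probe* is a polygonal arc that starts on $\partial\mathbb D$ and is otherwise in $\mathbb D$, with vertices in fixed countable dense sets. For any two distinct loops, some probe meets the first and avoids the closure of the second. This is because the exterior of a Jordan curve is connected.

**Lemma 5.** *A fixed boundary point is almost surely met by no loop.*

*Proof.* By (R) with $A=\{1\}$, the event that no loop meets 1 has probability 0 or 1.

In $\mathbb H$, consider the bounded loops that meet 0. The supremum of their radii is finite by local finiteness, and its law is dilation invariant. So there are no such loops. Hence a loop meeting 1 in $\mathbb D$ meets every point of a fixed countable dense subset of $\partial\mathbb D$, and so equals $\mathbb D$. Probability 0 would therefore make the ensemble trivial. ∎

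Suppose that there are almost surely no boundary loops. If two loops touched, applying (R) to a probe that meets only one of them would produce a boundary loop of some component $V$. So all closures are disjoint, and (A) applies.

**From now on we assume that boundary loops occur with positive probability.**

If $|Z(O)|\ge2$, the components of $\partial O\cap\mathbb D$ are chords. We orient each so that $O$ lies in its hull, and call them the *chords of $\Gamma$*. Their pockets are the components of $\mathbb D\setminus\overline O$. There are at least two of them, because $Z(O)$ contains no arc by Lemma 5.

**Lemma 6.** *For measurable $F\ge0$, summing over loops with $|Z(O)|\ge2$ and their pockets $V$,*
$$\mathbb E\sum_{O,V}F(O,V,\Gamma\setminus\Gamma|_V,\Gamma|_V)=\mathbb E\sum_{O,V}\int F(O,V,\Gamma\setminus\Gamma|_V,\Gamma')\,P_V(d\Gamma').$$
*In particular, given $O$ in this Palm sense, its pockets contain independent samples of the ensemble.*

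*Proof.* Enumerate the probes as $A_1,A_2,\dots$. Some probe reaches $O$ through another pocket and avoids $\overline V$. Let $n(O,V)$ be the first index of a probe that meets $O$ and avoids $\overline V$.

If $n(O,V)=n$, then $O\in\Gamma_{A_n}$ and $V$ is a component of $\mathbb D\setminus X_{A_n}$. The set of such pairs $(O,V)$ is determined by $\Gamma_{A_n}$. Apply (R) to $A_n$ and sum over $n$. ∎

**Lemma 7.** *Almost surely, distinct loops have disjoint contact sets.*

*Proof.* Suppose that $x\in Z(O_1)\cap Z(O_2)$. Then $x$ is an endpoint of a component of $\partial\mathbb D\setminus Z(O_1)$. Take a probe $A$ that meets $O_1$ but not $O_2$. Then $x\notin A$, and $x$ belongs to a countable set determined by $\Gamma_A$.

By local finiteness, $X_A\cup\partial\mathbb D$ is a locally connected continuum. No point outside $A$ disconnects it, since a closed Jordan domain minus a point is connected. So for each component $V$ of $\mathbb D\setminus X_A$, a conformal map $\mathbb D\to V$ extends continuously to the boundary, and $x$ has at most one preimage. By (R) and Lemma 5, no loop in $V$ meets any of these countably many points. This excludes $O_2$. ∎

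Let $m$ now denote the expected counting measure of the chords of $\Gamma$ in $\mathbb H$. Let $\widehat m$ be that of the pairs $(\eta,O)$, where $\eta$ is a chord of $O$. Write $m_V,\widehat m_V$ for their conformal images, and put $R(\eta)=\max_\eta|z|$.

**Lemma 8.** *For small $\delta$,*
$$m(-\delta\le a<b\le\delta,\ R\ge1)\le2,\qquad m(|a+1|\le\delta,\ |b-1|\le\delta)\le2.$$

*Proof.* Let $I$ be a boundary arc of a Jordan domain $V$, and let $J\subset\overline V$ be an arc meeting $\partial V$. If their extremal distance is large enough, then a loop meets both with $P_V$-probability at most $1/4$. To see this, map $V$ to $\mathbb H$, $I$ to $[-1,1]$ and a point of $J$ to $\infty$. Large extremal distance forces $J$ to lie outside a large disc. The bound follows from Lemma 5 and local finiteness.

Consider a chord $\eta$ in the first set. Call it *leading* if no loop in $V(\eta)$ meets both $[-\delta,\delta]$ and $\{|z|\ge R(\eta)\}$. A loop joining $[-\delta,a]$ to the latter set meets the arc of $\{|z|=R(\eta)\}$ that runs from $-R(\eta)$ to its first point on $\eta$. The extremal distance from $[-\delta,a]$ to this arc is at least $\pi^{-1}\log(1/\delta)$. The same holds on the right. By Lemma 6, the expected number of leading chords is at least half the first mass.

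There is at most one leading chord. Indeed, two chords in the first set belong to different loops, and their hulls are nested or disjoint. If they are nested, the inner chord is not leading. If they are disjoint, a chord with the smaller value of $R$ is not leading. This proves the first bound.

The chords in the second set have nested hulls. Call one *leading* if no loop in its pocket meets both $[-1-\delta,-1+\delta]$ and $[1-\delta,1+\delta]$. Only the outermost can be leading, and the same argument applies. ∎

By Lemma 8 and Möbius invariance, we can disintegrate:
$$\widehat m=C\iint\widehat Q_{\mathbb H,a,b}\,\frac{da\,db}{(a-b)^2},\qquad 0\le C<\infty.\tag{7}$$
If $C>0$, the $\widehat Q_{\mathbb H,a,b}$ form a conformally invariant family of probability laws.

**Lemma 9.** *Almost surely, no contact set has an isolated point. In particular $C>0$.*

*Proof.* If $C>0$, then under $\widehat Q_{\mathbb H,0,\infty}$ the set $Z(O)\cap(0,\infty)$ is dilation invariant in law. So it is either empty or accumulates at both 0 and $\infty$. Consequently a contact set with an isolated point has at most two points. This also holds if $C=0$.

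Let $O_i$ be the loop containing $i$, if there is one. Let $n\le2$ be the expected number of its isolated contact points. By rotation invariance about $i$, the expected number in $J=[\varepsilon,2\varepsilon]$ is $n\,\omega_{\mathbb H}(i,J)$, where $\omega$ denotes harmonic measure.

Apply (R) to $A=[-\varepsilon,0]$, and let $V$ be the component containing $i$, if any. If $O_i$ meets $A$ and has an isolated contact point in $J$, then it has exactly two contact points, at distance at most $3\varepsilon$. The probability of having exactly two contact points this close tends to 0. By rotation invariance, this case contributes $o(\varepsilon)$.

If $O_i$ does not meet $A$, its contact points lie outside $X_A$ by Lemma 7. Those that are isolated in $\mathbb H$ are then isolated in $V$. Hence
$$n\,\omega_{\mathbb H}(i,J)\le o(\varepsilon)+n\,\mathbb E\,\omega_V(i,J\setminus X_A).$$
By scaling, $\mathbb E\,\omega_V(i,J\setminus X_A)/\omega_{\mathbb H}(i,J)$ converges to the probability that an independent Brownian excursion from a uniform point of $[1,2]$ to $\infty$ avoids $X_{[-1,0]}$. This is less than 1, because boundary loops occur. So $n=0$. ∎

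**Proposition 10.** *Under $\widehat Q_{\mathbb H,a,b}$, the chord is SLE$_\kappa(\kappa-2)$ for some $\kappa\in(0,4)$.*

*Proof.* By Lemma 6, both sides of (1) equal the expected counting measure of ordered pairs of chords whose hulls have disjoint closures. Theorem 2 with $h=1$ gives $\rho=\kappa-2$ and $\kappa\le4$.

Suppose that $\kappa=4$. For SLE$_4(2)$ from 0 to $\infty$ with force point $Y_t\ge W_t$, Itô's formula shows that
$$2\pi-\arg(g_t(z)-W_t)-\arg(g_t(z)-Y_t)$$
is a martingale with values in $[0,2\pi]$. It tends to 0 if $z$ lies in the pocket. It follows that $\widehat Q_{\mathbb H,a,b}(i\in K)\ge\omega_{\mathbb H}(i,[a,b])$. Inserting this in (7) makes the first mass in Lemma 8 infinite, a contradiction. ∎

The mirror image of $\Gamma$ is also an ensemble, and by (D) it has the same $\kappa$. So the law of the chord is invariant under reflection combined with reversal. In particular, Lemma 4(a) holds at both endpoints.

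**Proposition 11.** *There is a dilation-invariant law $P^*$ on Jordan domains $O^*\subsetneq\mathbb H$ that agree with $\mathbb H$ near each point of $(0,\infty)$, with the following property. Under $\widehat m$ and given $\eta$, the loop $O$ is the image of a sample of $P^*$ under a conformal map $(\mathbb H;0,\infty)\to(K(\eta);b,a)$.*

*Proof.* For $x$ inside the base, let $O^*$ be the image of $O$ under the conformal map $K(\eta)\to\mathbb H$ that sends $(a,x,b)$ to $(\infty,-1,0)$. By conformal invariance, its law $P^*$ under $\widehat Q_{V,a,b}$ does not depend on $(V,a,x,b)$. Varying $x$ shows that $P^*$ is dilation invariant. Lemma 5 gives $O^*\ne\mathbb H$. It remains to prove that $O^*$ is independent of $\eta$.

Let $f\ge0$ be bounded and measurable. Let $B$ restrict $a$ and $b$ to small intervals on either side of a fixed $x$. Counting pairs of chords in both orders with Lemma 6 gives
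$$\int_B\widehat m(d\eta,dO)\,f(O^*)\,m_{V(\eta)}(d\eta')=P^*(f)\,m(d\eta')\,m_{V(\eta')}(B),$$
for $\eta'$ whose base avoids all the bases allowed by $B$.

Let $f$ range over a countable determining class containing 1, and disintegrate over the endpoints of $\eta'$. After a Möbius map, we may assume that the identity holds for the endpoints $(0,\infty)$.

Let $\nu_f$ be the image of $\mathbf 1_B\,f(O^*)\,(H_{V(\eta)}/H_{\mathbb H})(0,\infty)\,\widehat m$ under $\psi_{V(\eta)}$. Let $\mu$ be the law of $\psi_{K(\eta')}$ under $\widehat Q_{\mathbb H,0,\infty}$. The identity gives $\nu_f*\mu=P^*(f)\,\nu_1*\mu$. By Lemma 3, $\nu_f=P^*(f)\,\nu_1$. Since $\psi_{V(\eta)}$ determines $\eta$, this is the required independence. ∎

Thus $\widehat m$ is determined by $\kappa$, $P^*$ and $C$.

## 5. Two touching loops

A *triangle* is a pair of chords of $\Gamma$ in $\mathbb H$, $\eta$ from $a$ to $b$ and $\eta'$ from $a'$ to $b'$, such that
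$$a<b<a'<b'\qquad\text{and}\qquad\eta\cap\eta'\ne\emptyset.$$
The two chords belong to different loops and have disjoint hulls. Let $w$ be the first point of $\eta$ that lies on $\eta'$. By planarity it is also the last point of $\eta'$ that lies on $\eta$. We use the following notation.

- $\zeta$ is the part of $\eta$ from $a$ to $w$, and $\zeta'$ is the part of $\eta'$ from $w$ to $b'$.
- $\Omega$ and $\Delta$ are the bounded and unbounded components of $\mathbb H\setminus(\zeta\cup\zeta')$.
- $V=V(\eta)$, $V'=V(\eta')$, $K=K(\eta)$, and $O$ is the loop of $\eta$.
- $N$ is the hull of $\zeta$, viewed as a chord of $V'$. Its pocket is $\Delta$.

Then $O\subset K\subset N\subset\Omega$. All four domains have $\zeta$ on their boundary, and $O$ agrees with $K$ near $w$.

Let $T$ be the expected counting measure of triangles. It has two descriptions.

**(T1)** The marginal of $(\eta',\zeta,O)$ is $m(d\eta')\,\widehat m_{V'}(d\zeta,dO)$, restricted to chords $\zeta$ from $(-\infty,a')$ to $\eta'\cap\mathbb H$.

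**(T2)** The marginal of $(\eta,\zeta')$ is $m(d\eta)\,m_V(d\zeta')$, restricted to chords $\zeta'$ from $\eta\cap\mathbb H$ to $(b,\infty)$.

To prove (T1), note that in a triangle $\zeta$ is a chord of $\Gamma|_{V'}$. Conversely, take such a chord $\zeta$ of a loop $O\subset V'$. This loop touches $\mathbb R$ at $a$, so by Lemma 9 it has further contact points, all in $(a,a']$. By Lemma 7 it avoids $a'$. Its chord in $\mathbb H$ that begins with $\zeta$ therefore forms a triangle with $\eta'$. Lemma 6 now gives (T1), and (T2) is the mirror statement.

By (T1) and Proposition 11, given $(\eta',\zeta)$, the loop $O$ is the image of a sample $O^*$ of $P^*$ under a conformal map $(\mathbb H;0,\infty)\to(N;w,a)$.

**Proposition 12.** *We have $\kappa>2$.*

*Proof.* Let $p\to w$ along $\zeta$. By (T1) and Lemma 4(a), $T$-almost everywhere,
$$\ell_\Delta/\ell_N\to\frac{\kappa}{4-\kappa}.$$
In (T2), the distribution of $w$ is absolutely continuous with respect to harmonic measure in $V$, and $\Delta$ is the pocket of $\zeta'$ in $V$. So Lemma 4(b) and (c) give
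$$\ell_\Delta/\ell_V\to\frac{4+\kappa}{4-\kappa},\qquad\ell_K/\ell_V\to\frac{4+\kappa}{4-\kappa}.$$
Since $\ell_O=\ell_K+O(1)$, we conclude that $\ell_O/\ell_N\to\kappa/(4-\kappa)$.

We now compute this limit from $O^*$. With $\phi=\psi_{O^*}^{-1}$, it equals $\lim_{x\downarrow0}\log\phi(x)/\log x$. By dilation invariance, $x\phi'(x)/\phi(x)$ is a stationary process in $\log x$. It is strictly greater than 1, by the Schwarz lemma for the reflected map and the fact that $O^*\ne\mathbb H$. By the ergodic theorem the limit is strictly greater than 1. Hence $\kappa>4-\kappa$. ∎

**Proposition 13.** *The law $P^*$ is determined by $\kappa$.*

*Proof.* Let $E=\{a\in[-2,-1],\ b'\in[1,2],\ \operatorname{Im}w\ge y\}$, with $y>0$ small enough that $T(E)>0$. We check with (T1) that $T(E)<\infty$. The chords $\eta'$ with base in $[-2,2]$ that reach height $y$ have finite mass, by Lemma 8 and (7). For each of them, the mass of the possible $\zeta$ is at most a constant times the mass of Brownian excursions from $[-2,-1]$ that reach height $y$.

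Work under the probability law $T(\cdot\mid E)$. By (T1), (T2) and Proposition 10, the law of $(\eta',\zeta)$ and the law of $(\eta,\zeta')$ each depend only on $\kappa$. We now zoom in at $w$.

Let $\Phi:\Omega\to\mathbb H$ send $(w,a,b')$ to $(0,1,-1)$, so that $\Phi(\zeta)=[0,1]$. For $U\in\{O,K,N\}$ and $\varepsilon<1$, let $\psi_U^\varepsilon\in\mathcal S$ be the conformal map from $\mathbb H$ onto $\varepsilon^{-1}\Phi(U)$ that sends $(0,1,\infty)$ to $(0,1,1/\varepsilon)$. The laws of $\psi_N^\varepsilon$ and $\psi_K^\varepsilon$ depend only on $\kappa$. Let $\pi^*$ be the law of $\psi_{O^*}$ under $P^*$. By dilation invariance of $P^*$,
$$\operatorname{Law}(\psi_O^\varepsilon)=\operatorname{Law}(\psi_N^\varepsilon)*\pi^*.\tag{8}$$

*The maps $\psi_O^\varepsilon$ and $\psi_K^\varepsilon$ become equal.* Fix conformal maps $\chi_U:(\mathbb H;0,\infty)\to(\Phi(U);0,1)$. Since $O$ agrees with $K$ near $w$, the map $\chi=\chi_K^{-1}\circ\chi_O$ extends analytically to 0, with $\chi'(0)>0$. With $t=\chi_O^{-1}(\varepsilon)$,
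$$(\psi_K^\varepsilon)^{-1}\circ\psi_O^\varepsilon(z)=\chi(tz)/\chi(t)\longrightarrow z\qquad(\varepsilon\to0).$$
So the distance between $\psi_O^\varepsilon$ and $\psi_K^\varepsilon$ in the compact semigroup $\mathcal S$ tends to 0 almost surely.

*The maps $\psi_N^\varepsilon$ do not degenerate.* Let $d$ be the diameter of the subarc of $\zeta$ from $p$ to $w$. By (D), $\log(1/d)\ge\alpha\ell_K-O(1)$. Beurling's estimate gives $\ell_\Omega\ge\frac12\log(1/d)-O(1)$. Since $K\subset N$, it follows that $\ell_N\le(2/\alpha)\ell_\Omega+O(1)$.

Now $1/(\psi_N^\varepsilon)'(1)$ is the derivative of $\log\chi_N^{-1}(\varepsilon)$ with respect to $\log\varepsilon$. Therefore, almost surely,
$$\limsup_{s\to\infty}\frac1s\int_0^s\frac{du}{(\psi_N^{e^{-u}})'(1)}\le\frac2\alpha.$$
So the set of $u$ with $(\psi_N^{e^{-u}})'(1)\ge\alpha/4$ has lower density at least $1/2$. By Fatou's lemma there is a deterministic sequence $\varepsilon_n\to0$ along which $(\psi_N^{\varepsilon_n})'(1)\ge\alpha/4$ with probability at least $1/3$.

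Pass to a subsequence along which the laws of $\psi_N^{\varepsilon_n}$ and $\psi_K^{\varepsilon_n}$ converge, to $\mu_N$ and $\mu_K$. All these choices depend only on $\kappa$. Then $\mu_N(\psi'(1)\ge\alpha/4)\ge1/3$, and (8) gives
$$\mu_K=\mu_N*\pi^*.$$
By Lemma 3, this equation determines $\pi^*$. ∎

## 6. Proof of Theorem 1

### 6.1 Existence

By (A), it remains to check that filled CLE$_{\kappa'}$ is an ensemble for $\kappa'\in(4,8)$. We use the following known facts.

- CLE$_{\kappa'}$ is a conformally invariant, locally finite family of continuous non-crossing loops, some of which touch the boundary [S1, MS].
- Let $A\subset\overline{\mathbb D}$ be compact, with $\mathbb D\setminus A$ simply connected. Given the loops that hit $A$, the other loops form independent copies of CLE$_{\kappa'}$ in the remaining components ([GMQ, §3.1]; see also [AMY, §2]).
- Outer boundaries of the loops are Jordan curves whose interior arcs have dimension $1+2/\kappa'$. For whole-plane CLE this follows from [ACSW, Theorems 1.1 and 1.2]. It passes to $\mathbb D$ because the whole-plane CLE, restricted to a Jordan domain cut out by one of its loops, is a CLE in that domain [GMQ].

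If $A$ is as in (R) and $\mathbb D\setminus A$ has several components, apply the second fact to each component in turn, after adding the others to $A$. This gives the same Markov property for $A$.

Any two filled loops are nested or have disjoint interiors, so the maximal ones form a configuration. A filled loop meets $A$ exactly when the loop itself does. The components of $\mathbb D\setminus X_A$ are therefore those remaining components that are not enclosed by a loop hitting $A$, and (R) follows.

By the dimension formula, the chords of this ensemble have parameter $\kappa=16/\kappa'$.

### 6.2 Uniqueness

Take a non-trivial ensemble with boundary loops. Its chord parameter $\kappa$ lies in $(2,4)$ by Propositions 10 and 12. So filled CLE$_{16/\kappa}$ has the same parameter. It remains to show that two ensembles $\Gamma,\widetilde\Gamma$ with the same $\kappa$ have the same law.

By Propositions 10, 11 and 13, their measures $\widehat m$ are proportional. Label them so that $C=\lambda\widetilde C$ with $0<\lambda\le1$.

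**The boundary loops of $\Gamma$ are a thinning of those of $\widetilde\Gamma$.** Every boundary loop in $\mathbb H$ has exactly one chord with $a<b$. So the intensity measures of boundary loops satisfy $M=\lambda\widetilde M$.

Let $M^{(n)}$ be the expected counting measure of ordered $n$-tuples of distinct boundary loops. Given the first loop, the other $n-1$ are boundary loops of its pockets, and by Lemma 6 these pockets carry independent ensembles. Induction on $n$ gives $M^{(n)}=\lambda^n\widetilde M^{(n)}$.

At most $k$ loops contain one of $k$ given points, so these moment measures determine the law. We may therefore obtain the boundary loops of $\Gamma$ by keeping each boundary loop of $\widetilde\Gamma$ independently with probability $\lambda$.

**The factor $\lambda$ equals 1.** Let $J_1=[-3,-2]$, $I=[-1,1]$ and $J_2=[2,3]$. Let $\mathcal E(X)$ be the mass of Brownian excursions from $J_1$ to $J_2$ that avoid $X$, normalized to have endpoint density $(a-b)^{-2}$ when $X=\emptyset$.

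Consider a chord from $J_1$ to $J_2$ whose loop $O$ does not meet $I$. Then $X_I$ lies in the closure of another pocket of $O$, and by Lemma 7 the chord avoids $X_I$. Such chords are thus exactly the chords from $J_1\setminus X_I$ to $J_2\setminus X_I$ of the configurations in the components of $\mathbb H\setminus X_I$. By (R) and (7),
$$C^{-1}\,\widehat m(a\in J_1,\ b\in J_2,\ \overline O\cap I=\emptyset)=\mathbb E\,\mathcal E(X_I).$$
The left side is the same for both ensembles. So $\mathbb E\,\mathcal E(X_I)=\mathbb E\,\mathcal E(\widetilde X_I)<\infty$.

In the thinning coupling, $X_I\subset\widetilde X_I$. A given excursion from $J_1$ to $J_2$ meets only finitely many loops of $\widetilde\Gamma_I$. If $\lambda<1$, all of these are deleted with positive conditional probability. The excursions that hit $\widetilde X_I$ have positive expected mass, so we would get $\mathbb E\,\mathcal E(X_I)>\mathbb E\,\mathcal E(\widetilde X_I)$. Hence $\lambda=1$, and the boundary loops of the two ensembles have the same joint law.

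**The boundary loops determine the ensemble.** Reveal the boundary loops. Then reveal the boundary loops of each remaining component, and continue in this way. By (R) with $A=\partial\mathbb D$, the law of the revealed family is the same for $\Gamma$ and $\widetilde\Gamma$.

As long as a given point lies in a remaining component, it falls into a revealed loop at the next step with a fixed positive probability, by conformal invariance. So almost surely no rational point stays in a remaining component forever. Every loop contains a rational point, so every loop is eventually revealed. Therefore $\Gamma$ and $\widetilde\Gamma$ have the same law. ∎
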